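# Hirota bilinear equations for the Gromov–Witten invariants of rational surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit Hirota bilinear equations for the total descendant potential of $\mathbb P^2$ and of every other smooth rational surface. We prove that their solutions are exactly the tau-functions of the Dubrovin–Zhang hierarchy of the surface. The usual sum of vertex operators over a root system is replaced by a theta series of Gaussian operators.

## 1. Introduction

### 1.1. Background

The Gromov–Witten invariants of a target with semisimple quantum cohomology are governed by its Dubrovin–Zhang (DZ) hierarchy [DZ, BPS]. That hierarchy is constructed from the invariants themselves. A basic problem is to describe it independently, by Hirota bilinear equations like those of KdV for a point [K].

Following Givental [G2], such equations have been found for:

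- simple singularities [GM];
- $\mathbb P^1$ [M1] and $\mathbb P^1_{a,b}$ [MT, CvL];
- Fano orbifold lines [MST], completed in type D by Cheng and Milanov [CM1, CM2];
- the three elliptic orbifold lines with three orbifold points, without the flows of the descendants of the unit [M3].

All these targets have dimension at most one. Milanov, Shen and Tseng [MST] note that no example of higher dimension is known, and $\mathbb P^2$ is singled out as a test case in [M2]. Cheng and Milanov [CM1] ask whether Hirota equations exist for any semisimple Frobenius manifold, and remark that dimension greater than one needs new ideas.

We solve the problem for all smooth projective surfaces with semisimple quantum cohomology. These are the rational surfaces. Indeed, rational surfaces are semisimple [Ba]. Conversely, a semisimple surface has $b_1=0$ [HMT], and it is uniruled because its point class is not nilpotent. To our knowledge the results are new already for $\mathbb P^2$.

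### 1.2. The equations

By deformation invariance we may take $X$ to be one of the following:

- the blow-up $X_k$ of $\mathbb P^2$ at $k\ge0$ general points, with line class $h$ and exceptional classes $E_j$;
- the quadric $\mathbb P^1\times\mathbb P^1$, with rulings $f_1,f_2$.

Fix the ample class $D_0=(k+1)h-\sum E_j$, respectively $f_1+f_2$. The Novikov ring $\mathcal N$ is the span of $1$ and the $Q^\beta$ with $D_0\cdot\beta>0$, completed with respect to $D_0\cdot\beta$.

Let $H=H^*(X,\mathbb C)$ with the Poincaré pairing, and $c_1=c_1(X)$. Write $v\in H$ as $v_0+v_1+v_2\,\mathrm{pt}$, with $v_0,v_2\in\mathbb C$ and $v_1\in H^2$, and put $\theta v=v_0-v_2\,\mathrm{pt}$. The space $\mathcal H=H((z))$ has the symplectic form
$$\Omega(f,g)=\operatorname{Res}\,(f(-z),g(z)),$$
where Res takes the coefficient of $z^{-1}$. Write $f=f_++f_-$ with $f_+\in\mathcal H_+=H[[z]]$ and $f_-\in\mathcal H_-=z^{-1}H[z^{-1}]$. Define
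$$s=c_1\cup{}+z\big(z\partial_z+\tfrac32-\theta\big),\qquad U=(\lambda-s)^{1/2},\qquad \omega(v)=zU^{-1}z^{-1}v,$$
using binomial series at $\lambda=\infty$.

Let $\Delta$ be the constant-coefficient second-order operator in $y\in H[z]$ such that, for $f\in\mathcal H_-$,
$$\Delta\, e^{\Omega(y,f)}=\big(\Omega(U(U^{-1}f)_+,f)-v_0v_2\big)\,e^{\Omega(y,f)},\qquad v=\operatorname{Res}U^{-1}f. \tag{1}$$
These definitions use only the classical cohomology ring and $c_1$.

Let $\mathbf t=\sum t_mz^m$ be the descendant times. We consider $\tau=e^{F/\hbar}$, where $F\in\mathcal N[[\mathbf t,\hbar]]$ has zero Hessian at $\mathbf t=\hbar=Q=0$. The total descendant potential $\mathcal D=e^{F^X/\hbar}$ is of this form. Put
$$B_\tau(y)=\frac{\tau(\mathbf t+\sqrt{\hbar/2}\,y)\,\tau(\mathbf t-\sqrt{\hbar/2}\,y)}{\tau(\mathbf t)^2}=\exp\sum_{m\ge1}\frac{(\hbar/2)^{m-1}}{(2m)!}\,\partial_y^{2m}F .$$

For $L\in\operatorname{Pic}X$ let $\chi(L)=1+\frac12L\cdot(L+c_1)$. Let $\sigma\in H[z]$ and $\zeta$ be formal parameters. We say that $\tau$ **satisfies $(\mathrm H_L)$** if
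$$\sum_{n\in\mathbb Z}(-1)^n\,\frac{Q^{\,nL+\binom{n+1}{2}c_1}}{\lambda^{\chi(L+nc_1)}}\;e^{n\lambda\zeta}\;\big(e^{\Delta/2}B_\tau\big)\Big(U\sigma+\omega\big((n+\tfrac12)\lambda+L-\zeta\,\mathrm{pt}\big)\Big)\tag{$\mathrm H_L$}$$
**contains no negative powers of $\lambda$.**

The sum converges $Q$-adically because $D_0\cdot c_1>0$. Each coefficient of $B_\tau$ in $\mathbf t,\hbar,Q$ is even and of bounded degree in $y$. Also $s$ raises degree by one, where $\deg z=1$ and $H$ carries the complex degree. Hence each coefficient of $(\mathrm H_L)$ is a Laurent series in $\lambda^{-1}$.

After multiplication by $\tau^2$, the condition is a system of Hirota equations $P(D)\,\tau\cdot\tau=0$ with constant coefficients, involving all the times. As for the Toda lattice, they have infinite order.

**Theorem 1.** The total descendant potential of every smooth rational surface satisfies $(\mathrm H_L)$ for every $L$.

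**Theorem 2.** A series $\tau$ as above satisfies all $(\mathrm H_L)$ if and only if it is a tau-function of the DZ hierarchy of $X$. In particular, these equations and the string equation determine all descendant invariants of $X$ with at least one insertion, in all genera.

**Example.** For $\mathbb P^2$ take $L=-h$, $\sigma=-\frac13$, $\zeta=0$, and write $Q$ for $Q^h$. Since $U1=\omega(\lambda-c_1)$, the series becomes
$$\sum_{n\in\mathbb Z}(-1)^n\Big(\frac Q{\lambda^3}\Big)^{n(3n+1)/2}\big(e^{\Delta/2}B_\tau\big)\Big((n+\tfrac16)\sum_{m\ge0}\binom{2m}{m}\frac{\lambda^{1/2-m}}{4^m}\prod_{l=0}^{m-1}\big(3h+(l-\tfrac12)z\big)\Big).$$
At $\mathbf t=\hbar=0$, the coefficient of $Q\lambda^{-3}$ gives $\frac58N_1+\frac38N_1-1=0$, where $N_1$ is the number of lines through two points. The first term comes from the shift and the second from $\Delta$.

### 1.3. Method

As in [G2], we prove regularity at each eigenvalue of the Euler field by reduction to KdV. The new local ingredient, Lemma 3, is a form of the KdV bilinear identity in which the two copies of $\tau$ are exchanged around the point $\lambda$. It is suggested by the $\mathbb Z_2$ twist field of conformal field theory [DFMS, Z], although no conformal field theory is used in the proofs.

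The lemma gives a sufficient condition for Hirota equations on any semisimple Frobenius manifold (Proposition 4). For rational surfaces we verify this condition with an elliptic theta function. We do not verify it for other targets.

## 2. A twisted Heisenberg algebra

In §§2–4, $H$ is any finite-dimensional space with a nondegenerate symmetric form over an algebraically closed field $\mathbb K\supset\mathbb C$. Let $\mathcal E$ be a symmetric and $\theta$ a skew-symmetric operator on $H$. Define $s,U,\omega$ as above, with $\mathcal E$ in place of $c_1\cup$.

One checks on monomials that $[z^{-1},s]=1$, and that $s$ is self-adjoint for the symmetric form $\Omega(f,zg)$. Hence $Uz^{-1}U=(\lambda-s)z^{-1}-\frac12$, and
$$\Omega(Uf,Ug)=\Omega\big(f,(\lambda-s+\tfrac z2)g\big),\qquad \Omega(\omega(v),f)=(v,\operatorname{Res}U^{-1}f).\tag{2}$$

On polynomials in $y\in H[z]$ put $\hat f=\partial_{f_+}+\Omega(y,f_-)$, so that $[\hat f,\hat g]=\Omega(f,g)$. Define
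$$J(f)=\widehat{Uf},\qquad J_m(v)=J(vz^{-m-1}).$$
By (2), the commutators of these operators are *polynomial* in $\lambda$. Among the $J_m$ with $m\geq0$, the only nonzero commutator is
$$[J_0(v),J_0(v')]=(\theta v,v').$$

Let $\mathcal W$ be the $\mathbb K[\lambda]$-algebra with generators $J(f)$, linear in $f$, and these commutation relations. The operator $U$ is invertible and preserves $\mathcal H_+$. So after extending scalars to $\mathbb K((\lambda^{-1/2}))$, the map $A\mapsto A1$ identifies $\mathcal W/\mathcal WJ(\mathcal H_+)$ with the polynomials in $y$.

Let $Z(v)$ be a formal series in $v\in H$ whose coefficients depend on $\lambda$. By the Poincaré–Birkhoff–Witt theorem, there is a unique linear form $\Phi_Z$ on $\mathcal W$ that vanishes on $\mathcal WJ(\mathcal H_+)$ and on $J_m(v)\mathcal W$ for $m\ge1$, and satisfies $\Phi_Z(e^{J_0(v)})=Z(v)$. Each value $\Phi_Z(A)$ is a finite $\mathbb K[\lambda]$-linear combination of Taylor coefficients of $Z$.

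Put $\Lambda_Z(A1)=\Phi_Z(A)$. Every functional $\Lambda$ with $\Lambda J_m(v)=0$ for all $m\geq1$ has this form. The Baker–Campbell–Hausdorff formula gives, for $f\in\mathcal H_-$ and $b\in H$,
$$\Lambda_Z\big(e^{\Omega(y,f)}\big)=\exp\big(\tfrac12\Omega(U(U^{-1}f)_+,f)\big)\,Z(\operatorname{Res}U^{-1}f),\tag{3}$$
$$\Phi_Z\big(e^{J_0(v)}J_0(b)\big)=\nabla_bZ,\qquad \nabla_b:=\partial_b+\tfrac12(\theta v,b).\tag{4}$$

Put $\nu(p)=\frac12(p^2-\frac14)$. This is a nonnegative integer for $p\in\frac12+\mathbb Z$.

## 3. A lemma on KdV

In this section $H=\mathbb C$, $\theta=0$, $\mathcal E=u$ and $\mu=\lambda-u$. Identify $z^\ell$ with the function $\partial_w^{-\ell-1}w^{-1/2}$, a multiple of $w^{\ell+1/2}$. Then $z^{-1}=\partial_w$, $s=u+w$ and $U=\sqrt{\mu-w}$.

For $w=\xi^2$ put $f^\xi=-\sum_{m\in\mathbb Z}(-z)^m\partial_w^mw^{-1/2}$, so that $\Omega(g,f^\xi)$ is the value of $g$ at $\sqrt w=\xi$. The vertex operator
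$$\Gamma(\xi)=e^{\hat f^\xi_-}e^{\hat f^\xi_+}=\sum_n\Gamma_n\xi^n$$
satisfies $\Gamma(\xi)\Gamma(\xi')=\frac{\xi-\xi'}{\xi+\xi'}:\!\Gamma(\xi)\Gamma(\xi')\!:$. The KdV bilinear identity, in the normalization of [G2], says that
$$\Gamma_nB_\tau=0\quad\text{for all odd }n<0 .$$
Let $\mathcal K$ be the space of polynomials in $y$ killed by these operators.

The $\Gamma_n$ are neutral fermions: $\{\Gamma_n,\Gamma_m\}=2(-1)^n\delta_{n+m,0}$. The Schur $Q$-functions $\Gamma_{n_1}\cdots\Gamma_{n_l}1$, with $n_1>\dots>n_l>0$, form a basis of the polynomials [Mac, III.8]. So $\mathcal K$ is spanned by those with all $n_a$ even.

In particular every $B\in\mathcal K$ is even. For large $N$ we can therefore write
$$B=P_B(J_0,\dots,J_N)\,1,\qquad P_B\in\mathbb C[\mu^{\pm1}][j_0,\dots,j_N].$$

**Lemma 3.** Let $B\in\mathcal K$ and $p\in\frac12+\mathbb Z$. After the substitution
$$j_0=ip-\sum_{m=1}^N\frac{(-\mu)^m}{m!}j_m,$$
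the expression $\mu^{\nu(p)}P_B$ is a polynomial in $\mu,j_1,\dots,j_N$.

*Proof.* Put $j_m=0$ for $m>N$. Then $P_B(j)=\Lambda(B)$, where $\Lambda(1)=1$ and $\Lambda J_m=j_m\Lambda$ for $m\geq 0$. This functional is $\Lambda_{Z=1}$ composed with translation by the vector $\bar y\in\mathcal H_+$ satisfying $\Omega(\bar y,Uz^{-m-1})=j_m$.

Write $w=\mu\sin^2\vartheta$, so that $\omega(1)=2\vartheta$. By (2),
$$\bar y=2ip\,\vartheta+U\sigma,$$
where $\sigma=\sum_{m<N}\sigma_mz^m$ solves $\mu\sigma_m-m\sigma_{m-1}=(-1)^mj_m$ for $m\ge1$. Thus $U\sigma=\sqrt{w(\mu-w)}\,G(w)$, where $G$ is polynomial in $w,\mu$ and linear in $j_1,\dots,j_N$.

Next we compute the covariance $C(\xi,\xi')=\Omega(U(U^{-1}f_-^{\xi'})_+,f_-^\xi)$ in (3). As a function of $w$, the vector $f_-^{\xi'}$ is $\log\frac{\xi+\xi'}{\xi-\xi'}$. Its $w'$-derivative is the Cauchy kernel $K=\sqrt{w/w'}/(w-w')$, for which $(U^{-1}K)_-=U(w')^{-1}K$. Hence $\partial_{w'}C=(1-U(w)/U(w'))K$. Integrating,
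$$e^{C(\xi,\xi')}=\frac{\sin(\vartheta-\vartheta')}{\sin(\vartheta+\vartheta')}\cdot\frac{\xi+\xi'}{\xi-\xi'},\qquad e^{C(\xi,\xi)/2}=\frac1{\cos\vartheta}.$$

The space $\mathcal K$ is spanned by the coefficients of $\Psi=\sum_\pm\Gamma(\pm\xi_1)\cdots\Gamma(\pm\xi_l)1$, expanded in $|\xi_1|>\dots>|\xi_l|$. Put $T_a=e^{2i\vartheta_a}$, so that $w_a=\frac\mu4(2-T_a-T_a^{-1})$. We obtain
$$\Lambda(\Psi)=\sum_{T_a\to T_a^{\pm1}}\ \prod_{a<b}\frac{T_a-T_b}{T_aT_b-1}\ \prod_a\frac{2T_a^{p+1/2}}{1+T_a}\exp\Big(\frac\mu{4i}(T_a-T_a^{-1})\,G(w_a)\Big).$$

Multiply by $\prod_{a<b}(w_a-w_b)$ and take the coefficient of a monomial in $j_1,\dots,j_N$. The only possible poles on the torus are simple poles at $T_a=-1$. They cancel by invariance under $T_a\to T_a^{-1}$. So the result is a polynomial in $\mu^{\pm1}$ and the $w_a$.

It remains to bound this polynomial as $\mu\to0$ with generic $w_a$ fixed. In a given summand, suppose that $\alpha$ of the $T_a$ have order $\mu^{-1}$ and the other $\beta$ have order $\mu$. The exponentials are bounded. The remaining factors have order $\mu$ to the power
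$$\binom\alpha2+\binom\beta2-\alpha\beta-\alpha(p-\tfrac12)+\beta(p+\tfrac12)=\tfrac12(\alpha-\beta-p)^2-\tfrac12p^2\ \ge\ -\nu(p).$$
Dividing by $\prod(w_a-w_b)$ does not involve $\mu$, so the lemma follows. ∎

## 4. A criterion for Hirota equations

Assume that $\mathcal E$ has simple spectrum, with orthonormal eigenvectors $\mathbf e_u$ indexed by the eigenvalues $u$. Givental's symplectic series $R=1+R_1z+\cdots$ is characterized by
$$sR=R\big(\mathcal E+z(z\partial_z+\tfrac32)\big).$$
Define $\hat R$ on polynomials by $\hat R1=1$ and $\hat R\hat f=\widehat{Rf}\hat R$. Put $\mathcal K_R=\hat R(\bigotimes_u\mathcal K)$.

We use the Givental–Teleman theorem [G1, T] in the following form. In the variables $\mathbf t/\sqrt\hbar$, the ancestor potential $\mathcal A$ of a homogeneous semisimple theory is a series in $\sqrt\hbar$ with polynomial coefficients. Up to a scalar it equals $\hat R(\bigotimes_u\tau_u)$, where each $\tau_u$ is the Witten–Kontsevich tau-function with $\hbar$ rescaled and the times translated.

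Each $\tau_u$ satisfies KdV [K]. The operator $\hat R\otimes\hat R$ commutes with orthogonal changes of the two sets of variables. Therefore
$$\text{every Taylor coefficient of }B_{\mathcal A}\text{ in }\mathbf t,\hbar\text{ lies in }\mathcal K_R.\tag{5}$$

Put $J^u_m=J(R\mathbf e_uz^{-m-1})$. For $B=\hat R(\bigotimes B_u)$ we have $B=P_B1$, where
$$P_B=\prod_uP_{B_u}(J^u_0,J^u_1,\dots)\in\mathcal W[\det(\lambda-\mathcal E)^{-1}].$$
Extend $B\mapsto P_B$ linearly.

Fix $u$ and put $\mu=\lambda-u$. The series $g=z^{-1}e^{-\mu/z}R\mathbf e_u\in\mathcal H[[\mu]]$ is killed by $\lambda-s+\frac z2$. Hence $b=\operatorname{Res}g$ satisfies
$$(\lambda-\mathcal E)\,\partial_\lambda b=\theta b,\qquad b|_{\lambda=u}=\mathbf e_u.\tag{6}$$
This determines $b\in H[[\mu]]$, because the residue of (6) at $u$ is nilpotent. Thus $b$ is a period of *half-integer* order of the second structure connection.

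**Definition.** $Z$ has **property $(\mathrm T_u)$** if
$$Z=\sum_{p\in\frac12+\mathbb Z}\mu^{\nu(p)}Z_p,\qquad Z_p\in\mathbb K[[\mu,v]],\qquad\nabla_bZ_p=ipZ_p .$$

**Proposition 4.** If $Z$ has property $(\mathrm T_u)$, then $\Phi_Z(AP_B)$ has no pole at $\lambda=u$, for all $A\in\mathcal W$ and $B\in\mathcal K_R$.

*Proof.* We may assume $Z=\mu^{\nu(p)}Z_p$ and that $B$ is a product. The factors of $P_B$ belonging to other eigenvalues are regular at $u$, so we absorb them into $A$.

Let $\Pi_N=\sum_{m\le N}\frac{(-\mu)^m}{m!}J^u_m$, the truncation of $J(g)$. By (2) it is central modulo $\mu^{N+1}$. So, modulo $\mu^{N+1}$, the form $A\mapsto\Phi_{Z_p}(A(\Pi_N-ip))$ is again of the type $\Phi_{Z'}$. By (4), $Z'=(\nabla_b-ip)Z_p=0$. Thus $\Phi_{Z_p}$ takes values divisible by $\mu^{N+1}$ on $\mathcal W(\Pi_N-ip)$.

Let $d$ be the order of the pole of $P_{B_u}$ at $\mu=0$. By Lemma 3,
$$\mu^{\nu(p)}P_{B_u}(J^u)=P'+\mu^{-d}P''(\Pi_N-ip),\qquad P',P''\in\mathcal W .$$
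Taking $N\ge d$ finishes the proof. ∎

## 5. A heat equation

Return to a rational surface $X$, and fix $L$. Unadorned $s,U,J$ refer to $c_1\cup$. A superscript $\mathcal E$ refers to small quantum multiplication $\mathcal E=c_1\bullet$. This operator has simple spectrum: for the quadric its eigenvalues are $\pm2\sqrt{Q^{f_1}}\pm2\sqrt{Q^{f_2}}$, and for $X_k$ see §6.3.

Say that a functional **has profile $Y$** if it equals $\Lambda_Z$ for
$$Z(v)=e^{-v_0v_2/2+L\cdot v_1}\,Y(v_2).$$
Such functionals are exactly those satisfying
$$\Lambda J_m(v)=0\ \ (m\ge1),\qquad\Lambda J_0(1)=0,\qquad\Lambda J_0(D)=(L\cdot D)\Lambda\ \ (D\in H^2),\tag{7}$$
and $Y(\zeta)=\Lambda(e^{\zeta J_0(\mathrm{pt})}1)$. On profiles, $\nabla_b$ acts as
$$\mathsf J(b)=b_2\,\partial_\zeta+L\cdot b_1-b_0\,\zeta .$$
We say that $Y$ has property $(\mathrm T_u)$ if $Z$ does.

For $r=n+\frac12$ put $\Lambda_r(B)=(e^{\Delta/2}B)(\omega(r\lambda+L))$. By (1)–(3), $\Lambda_r$ has profile $e^{r\lambda\zeta}$. Composing it with $e^{\zeta J_0(\mathrm{pt})}$ multiplies its $Z$ by $e^{r\lambda\zeta-\zeta v_0}$. Up to a Novikov monomial and a factor $e^{\lambda\zeta/2}$, the series $(\mathrm H_L)$ is therefore
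$$\Lambda\big(e^{\zeta J_0(\mathrm{pt})}e^{J(\sigma)}B_\tau\big),\qquad \Lambda=\sum_n(-1)^nC_r\Lambda_r,\qquad C_r=\frac{Q^{rL+r^2c_1/2}}{\lambda^{\chi(L+nc_1)}}.\tag{8}$$
Overall Novikov monomials play no role, and we discard them when convenient.

Define $S(z)$, $W$ and $\iota$ by
$$(Sv,v')=(v,v')+\sum_\beta Q^\beta\Big\langle\frac v{z-\psi},v'\Big\rangle_{0,2,\beta},$$
$$W(y)=\sum_\beta Q^\beta\langle y(\psi),y(\psi)\rangle_{0,2,\beta},\qquad(\iota B)(y)=e^{W(y)/2}B\big((Sy)_+\big).$$
The quantum differential equation and the descendant–ancestor correspondence [G1] give
$$Ss=s^{\mathcal E}S,\qquad J(f)\,\iota=\iota\,J^{\mathcal E}(Sf),\qquad B_{\mathcal D}=\iota B_{\mathcal A}.\tag{9}$$
Here $\mathcal A$ is the ancestor potential at $0\in H$, evaluated at the times $(S\mathbf t)_+$.

Since $S=1+O(z^{-1})$, the functional $\Lambda_r\iota$ satisfies (7) for $J^{\mathcal E}$. So $\Lambda\iota$ has profile
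$$Y=\sum_n(-1)^nY_r,\qquad Y_r=C_r\,\Lambda_r\big(e^{\zeta J_0(\mathrm{pt})}e^{W/2}\big).$$
The leading term of $Y_r$ is $C_re^{r\lambda\zeta}$, and its Novikov coefficients lie in $e^{r\lambda\zeta}\mathbb C[\lambda^{\pm1},\zeta]$. The series $Y$ is homogeneous for $\deg\lambda=1$, $\deg\zeta=-1$, $\deg Q^\beta=c_1\cdot\beta$.

For $D\in H^2$ let $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$. Put $M_D=D\bullet(\lambda-\mathcal E)^{-1}$, and $M_1=(\lambda-\mathcal E)^{-1}$. With dual bases $\phi_\alpha,\phi^\alpha$ of $H$, define
$$\mathsf H_D=\tfrac12\sum_\alpha\mathsf J(\phi^\alpha)\,\mathsf J(M_D\phi_\alpha)+\tfrac18\operatorname{tr}M_D .$$

**Lemma 5.** $\partial_DY_r=\mathsf H_DY_r$.

*Proof.* Write $U^{\mathcal E}(v/z)=U_0v/z+U_1v+O(z)$. Then $U_0=(\lambda-\mathcal E)^{1/2}$ and $U_0U_1+U_1U_0=\theta-\frac12$. It follows that
$$J_0^{\mathcal E}(\mathbf e_u)^2\,1=(\lambda-u)(\mathbf e_u,y_0)^2-\tfrac14,$$
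where $y_0$ is the constant term of $y$. Summing over $u$ gives
$$\tfrac12(D\bullet y_0,y_0)=\Big(\tfrac12\sum_\alpha J_0^{\mathcal E}(\phi^\alpha)J_0^{\mathcal E}(M_D\phi_\alpha)+\tfrac18\operatorname{tr}M_D\Big)1.\tag{10}$$
As an identity of series in $\lambda^{-1}$, this also holds at $Q=0$. There $\mathsf H_D$ becomes
$$\mathsf H_D^0=\frac{L\cdot D}{\lambda}\,\partial_\zeta+\frac{c_1\cdot D}{2\lambda^2}\,\partial_\zeta^2,$$
whose eigenvalue on $e^{r\lambda\zeta}$ is $\kappa=D\cdot(rL+r^2c_1/2)$.

Let $\mathsf L=\frac12(D\cup y_0,y_0)+\partial_{(D\cup y/z)_+}$. The divisor equation and the genus-zero topological recursion relation give
$$(\partial_D+\mathsf L)e^{W/2}=\iota\big(\tfrac12(D\bullet y_0,y_0)\big).\tag{11}$$
The operator $z^{-1}D\cup$ commutes with $s$, so $[\mathsf L,J_m(v)]=-J_{m+1}(D\cup v)$. Hence $\Lambda_r\mathsf L$ satisfies (7), and $\mathsf L$ commutes with $J_0(\mathrm{pt})$. By (10) at $Q=0$, the profile of $\Lambda_r\mathsf L$ is $\mathsf H_D^0e^{r\lambda\zeta}$. Thus $\Lambda_r\mathsf L=\kappa\Lambda_r$.

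Now apply $C_r\Lambda_re^{\zeta J_0(\mathrm{pt})}$ to (11), and use (10) and $\partial_DC_r=\kappa C_r$. ∎

The operator $\mathsf H_D^0-\kappa$ is locally nilpotent on $e^{r\lambda\zeta}\mathbb C[\lambda^{\pm1},\zeta]$. So $m+\kappa-\mathsf H_D^0$ is invertible there for $m\ne0$, and Lemma 5 determines $Y_r$ from its leading term. We call this **the recursion**.

## 6. The theta function

For $X_k$ put $a_0=Q^h$ and $a_j=Q^{E_j}$. When speaking of eigenvalues, we give $a_1,\dots,a_k$ complex values algebraically independent over $\mathbb Q$, and let $\mathbb K$ be the algebraic closure of $\mathbb C((a_0))$. For the quadric we give both Novikov variables such values, and $\mathbb K=\mathbb C$.

**Proposition 6.** The series $Y$ contains no negative powers of $\lambda$, and it has property $(\mathrm T_u)$ at every eigenvalue $u$ of $\mathcal E$.

### 6.1. The plane

Write $a=a_0$ and $L=lh$. Conjugation by $e^{l\lambda\zeta/3}$ turns $\mathsf J(v)$ into the same operator for $L=0$, minus the scalar $\frac l3((\lambda-\mathcal E)1,v)$. This scalar changes $\mathsf H_h$ only by an additive constant. It vanishes for $v=b$, since by (6) it is constant in $\lambda$, and it is zero at $\lambda=u$.

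So we may replace $Y_r$ by $e^{l\lambda\zeta/3}Y_r$ and use the operators for $L=0$. The leading term of $Y_r$ is then $a^{\rho^2/6}\lambda^{-\nu(\rho)}e^{\rho\xi}$, where
$$\rho=3r+l\in\tfrac12+\mathbb Z,\qquad\xi=\lambda\zeta/3 .$$
Put $x=a/\lambda^3$ and $\mathrm d=x\partial_x$. From $h^{\bullet3}=a$ one finds
$$\mathsf H_h=\frac1{1-27x}\Big(\tfrac16\partial_\xi^2+\tfrac92x\xi^2-9x\,\xi\partial_\xi-\tfrac98x\Big).\tag{12}$$

We use the cubic theory of theta functions [BBG1, BBG2]. Let
$$\varpi={}_2F_1(\tfrac13,\tfrac23;1;27x),\qquad\varpi_*={}_2F_1(\tfrac13,\tfrac23;1;1-27x),$$
$$q=\exp\Big(-\frac{2\pi\varpi_*}{\sqrt3\,\varpi}\Big),\qquad q_*=\exp\Big(-\frac{2\pi\varpi}{\sqrt3\,\varpi_*}\Big).$$
Then $q=x+O(x^2)$, and $q_*$ is holomorphic with a simple zero at $27x=1$. Both $\varpi$ and $\varpi_*$ solve $\mathrm d((1-27x)\,\mathrm d\varpi)=6x\varpi$, and $\mathrm d\log q=(1-27x)^{-1}\varpi^{-2}$. With $\eta(q)=q^{1/24}\prod(1-q^m)$,
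$$\frac{\eta(q)^3}{\eta(q^3)}=(1-27x)^{1/3}\varpi,\qquad\frac{\eta(q^3)^3}{\eta(q)}=x^{1/3}\varpi,\qquad\eta(q^{1/3})^3+3\eta(q^3)^3=\eta(q)\varpi.\tag{13}$$
In particular $\eta(q)=x^{1/24}(1-27x)^{1/8}\varpi^{1/2}$.

Put $\gamma=\frac32\big(9x-(1-27x)\,\mathrm d\log\varpi\big)$, and define $\gamma_*$ likewise from $\varpi_*$. The function
$$(1-27x)^{-1/8}\varpi^{-1/2}q^{\rho^2/6}\exp(\rho\xi/\varpi+\gamma\xi^2)$$
is killed by $\mathrm d-\mathsf H_h$. Indeed, the terms in $\xi^0$, $\xi^1$, $\xi^2$ are respectively the formula for $\mathrm d\log q$, the definition of $\gamma$, and the equation for $\varpi$. By the recursion, up to sign and a power of $a$,
$$Y=\frac{e^{\gamma\xi^2}}{\eta(q)}\sum_{\rho\in\rho_0+3\mathbb Z}(-1)^{(\rho-\rho_0)/3}q^{\rho^2/6}e^{\rho\xi/\varpi},\qquad\rho_0\in\{\pm\tfrac12,\tfrac32\}.\tag{14}$$

*Polynomiality.* Euler's series for $\eta$, Jacobi's series for $\eta^3$, and (13) give
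$$(Y,\partial_\zeta Y)|_{\zeta=0}=(1,\pm\lambda/6)\ \text{ for }\rho_0=\pm\tfrac12,\qquad (Y,\partial_\zeta Y)|_{\zeta=0}=(0,a^{1/3})\ \text{ for }\rho_0=\tfrac32 .$$
The function (14) satisfies $(\mathrm d+\frac1{24})Y=\mathsf H_hY$, and $\mathrm d=\frac13(\zeta\partial_\zeta-\lambda\partial_\lambda)$. In the variables $\lambda,\zeta$ this reads
$$3\partial_\zeta^2Y=\lambda^2\big(\tfrac1{12}+\tfrac23\zeta\partial_\zeta\big)Y-\tfrac23(\lambda^3-27a)\,\partial_\lambda Y-a\lambda\zeta^2Y .$$
By induction, every Taylor coefficient of $Y$ in $\zeta$ is a polynomial in $\lambda$.

*Property $(\mathrm T_u)$.* The eigenvalues are the roots of $27x=1$. The formula for $\mathrm d\log q$ gives $\gamma_*-\gamma=3\sqrt3/(4\pi\varpi\varpi_*)$. So for $0<27x<1$, Poisson summation turns (14) into
$$Y=\frac{3^{-1/4}\,e^{\gamma_*\xi^2}}{x^{1/24}(1-27x)^{1/8}\varpi_*^{1/2}}\sum_{p\in\frac12+\mathbb Z}e^{-2\pi ip\rho_0/3}\,q_*^{p^2/2}\,e^{i\sqrt3\,p\,\xi/\varpi_*}.$$
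The $p$-th term is $\mu^{\nu(p)}$ times a function holomorphic at $\lambda=u$.

Eliminating $b_1$ from (6) gives
$$(\lambda^3-27a)\,\partial_\lambda b_2=9b_0-\lambda^2b_2,\qquad(\lambda^3-27a)\,\partial_\lambda b_0=\lambda^2b_0-3a\lambda b_2 .$$
Since $(\mathbf e_u,1)^2=3/u^2$, the regular solution is, up to sign, $b_2=\sqrt3\,\varpi_*/\lambda$ and $b_0=\frac29\lambda^2\gamma_*b_2$. Thus
$$\mathsf J(b)=\frac{\varpi_*}{\sqrt3}(\partial_\xi-2\gamma_*\xi),$$
which multiplies the $p$-th term by $ip$. This proves Proposition 6 for $\mathbb P^2$.

### 6.2. Propagation of local expansions

For any $X$ and $u$, the kernel of $\mathsf J(b)-ip$ is spanned by
$$G_p=\exp\Big(\frac{(ip-L\cdot b_1)\zeta+\frac12b_0\zeta^2}{b_2}\Big).$$

Suppose that the Novikov variables are specialized to monomials in a variable $\varepsilon$, with $\varepsilon\partial_\varepsilon=\partial_D$ at fixed $\lambda$. Let $u\in\mathbb C[[\varepsilon]]$ be an eigenvalue, with eigenprojector $\mathrm{pr}$, and let $\mathcal O=\mathbb C[[\mu,\varepsilon]]$.

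**Lemma 7.** Assume that $\mu M_1$ and $\mu M_D$ have entries in $\mathcal O$, and that $(\mathrm{pr}\,1,1)\ne0$ at $\varepsilon=0$. Then $G_p\in\mathcal O[[\zeta]]$. If moreover $\mathsf H_DG_p=\kappa G_p$ at $\varepsilon=0$, with $\kappa\in\mathbb C$, then there is $g_p\in1+\varepsilon\mathcal O$ such that
$$(\varepsilon\partial_\varepsilon+\kappa-\mathsf H_D)\big(\mu^{\nu(p)}g_pG_p\big)=0 .$$

*Proof.* The projector is the residue of $M_1$, so it is regular in $\varepsilon$. Hence so is $\mathbf e_u=\mathrm{pr}\,1/(\mathrm{pr}\,1,1)^{1/2}$. Equation (6) then gives $b\in H\otimes\mathcal O$, with $b_2$ a unit.

The series $e^{u/z}R\mathbf e_u$ solves the quantum differential equation $z\partial_D=D\bullet$. Therefore $\partial_Db=-D\bullet\partial_\lambda b=-M_D\theta b$. Since $[\mathsf J(v),\mathsf J(v')]=(\theta v,v')$, the operator $\partial_D-\mathsf H_D$ commutes with $\mathsf J(b)$. So it multiplies $\mu^{\nu(p)}G_p$ by a scalar $\alpha\in\mu^{-1}\mathcal O$.

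Modulo operators with coefficients in $\mathcal O$,
$$\mathsf H_D\equiv\frac{\partial_Du}{2\mu}\big(\mathsf J(b)^2+\tfrac14\big),$$
which acts on $G_p$ by $-\nu(p)\,\partial_Du/\mu=\partial_D\log\mu^{\nu(p)}$. Thus $\alpha\in\mathcal O$. By hypothesis $\alpha+\kappa\in\varepsilon\mathcal O$, and we solve $\varepsilon\partial_\varepsilon\log g_p=-(\alpha+\kappa)$. ∎

### 6.3. Blow-ups

Let $X$ be the blow-up of a surface $\bar X$ at $k$ points, where either $\bar X=\mathbb P^2$, or $\bar X$ is the quadric and $k=1$. In this subsection $E_j$ are the exceptional classes of $X\to\bar X$, $a_j=Q^{E_j}$, and $h$ is the pull-back of $\mathcal O(1)$ or $\mathcal O(1,1)$. Bars denote objects on $\bar X$, with $\bar L$ the push-forward of $L$.

We use the following facts [GP, Hu]. The only nonzero classes contributing to the quantum product are the $E_j$ and the classes $\bar\beta-\sum m_jE_j$ with $\bar\beta\ne0$ and all $m_j\ge0$. When all $m_j=0$, the invariants are those of $\bar X$. At $\bar Q=0$ the only corrected product is $E_j\bullet E_j=-\mathrm{pt}+a_jE_j$.

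Put $\delta=\det(\lambda-\mathcal E)/(a_1\cdots a_k)$. Divide the row of $E_j$ by $a_j$ in the matrices $\lambda-\mathcal E$ and $D\bullet$. This shows that $\delta$, $\delta M_1$ and $\delta M_D$ are polynomials in $\lambda$ whose coefficients are power series in $\bar Q$ and the $a_j^{-1}$. At $\bar Q=0$,
$$\delta=\lambda^{\dim\bar H}\prod_j(1+\lambda/a_j).$$
At $a_1^{-1}=\dots=a_k^{-1}=0$, in the decomposition $H=\bar H\oplus\bigoplus\mathbb CE_j$,
$$\delta=\det(\lambda-\bar{\mathcal E}),\qquad M_1=\bar M_1\oplus0,\qquad M_h=\bar M_h\oplus0,\qquad M_{\sum E_j}=0\oplus1.\tag{15}$$
For the last formula use $\sum E_j=\bar c_1-c_1$. In particular the eigenvalues for $X_k$ are simple. There are $k$ of the form $-a_j+O(a_0)$, and three asymptotic to the cube roots of $27a_0$.

**Step 1: comparison with $\bar X$.** Put $l_j=L\cdot E_j$ and $p_j=r+l_j$. Multiply all $Y_r$ by $\prod a_j^{1/8-l_j^2/2}$.

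At $\bar Q=0$, the operator $M_{E_j}$ is multiplication by $(E_j+\mathrm{pt}/\lambda)/(\lambda+a_j)$. Hence
$$\mathsf H_{E_j}=\frac\lambda{\lambda+a_j}\,\nu\big(l_j+\partial_\zeta/\lambda\big)+\tfrac18-\tfrac12l_j^2 .$$
Also $\chi(L+nc_1)=\chi(\bar L+n\bar c_1)-\sum\nu(p_j)$. So the leading term of $Y_r$ in $\bar Q$ is
$$\bar C_r\,e^{r\lambda\zeta}\prod_j(1+\lambda/a_j)^{\nu(p_j)}.\tag{16}$$

At $\bar Q=0$ we have $\mathsf H_h=\mathsf H_h^0$. The recursion for $D=h$ therefore shows that every $\bar Q$-coefficient of $Y_r$ is the expansion at $\lambda=\infty$ of an element of
$$e^{r\lambda\zeta}\,\mathbb C\big[\lambda^{\pm1},\zeta,a_j^{-1},(1+\lambda/a_j)^{-1}\big].\tag{17}$$
By (15), setting all $a_j^{-1}=0$ in (17) turns this recursion into that of $\bar X$. Hence
$$Y|_{a_j^{-1}=0}=\bar Y.\tag{18}$$

In Steps 2 and 3, $\bar X=\mathbb P^2$.

**Step 2: the eigenvalue $u=-a_j+O(a_0)$.** Take $\varepsilon=a_0$ and $D=h$. At $\varepsilon=0$,
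$$\mathbf e_u=i(E_j-\mathrm{pt}/a_j),\qquad b=i(E_j+\mathrm{pt}/\lambda),\qquad G_{p_j}=e^{r\lambda\zeta}.$$
So Lemma 7 applies with $p=p_j$. By (16) and the recursion, $Y_r$ equals $\varepsilon^\kappa\mu^{\nu(p_j)}g_{p_j}G_{p_j}$ times a function of $\lambda$ regular at $-a_j$. Thus the coefficients (17) have no pole at $\lambda=-a_j$. Summing over $r$ gives $(\mathrm T_u)$.

**Step 3: the other three eigenvalues.** By homogeneity, putting $a_0=\varepsilon^3$ is equivalent to putting $a_0=1$ and replacing each $a_j$ by $a_j/\varepsilon$. Do the latter, so that $D=\sum E_j$.

Expand the coefficients (17) in $\varepsilon$, and write $Y=\sum\varepsilon^mY^{(m)}$. By homogeneity, $Y^{(m)}\in\mathbb C((\lambda^{-1}))[[\zeta]]$. By (15), at $\varepsilon=0$ the operator $\mathsf H_D$ is the scalar $\kappa=\sum(\frac18-\frac12l_j^2)$. With the normalization of Step 1, Lemma 5 reads
$$\varepsilon\partial_\varepsilon Y=(\mathsf H_D-\kappa)Y .$$
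This determines each $Y^{(m)}$ from $Y^{(0)}=\bar Y$. Since $\bar Y$ is polynomial in $\lambda$, the coefficients of $Y^{(m)}$ lie in $\mathbb C[\lambda,(\lambda^3-27)^{-1}]$.

Near a root of $\lambda^3=27$, §6.1 gives $\bar Y=\sum_pk_p(\lambda)\,(\mu^{\nu(p)}G_p)|_{\varepsilon=0}$ with $k_p$ regular. By Lemma 7, the series $\sum_pk_p\,\mu^{\nu(p)}g_pG_p$ solves the same equation as $Y$, with the same initial term. So it equals $Y$.

This proves $(\mathrm T_u)$. It also shows that the $Y^{(m)}$ have polynomial coefficients, so the $a_0$-coefficients of $Y$ have no pole at $\lambda=0$. By (17) and Step 2 they are polynomials in $\lambda$. Proposition 6 follows for all $X_k$.

**Step 4: the quadric.** Its one-point blow-up is $X_2$, for which the proposition is now known. Since $X_2$ is Fano, homogeneity shows that $\mathcal E$ and each $\zeta$-coefficient of $Y$ are finite sums. To each order in $\mu$, property $(\mathrm T_u)$ is then a system of algebraic identities over $\overline{\mathbb Q}$. So it holds for any algebraically independent values of the Novikov variables.

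Take the $Q^{f_j}$ generic and $a_1=1/\varepsilon$. Let $u$ be one of the four eigenvalues that are finite at $\varepsilon=0$. Then $Y=\sum_pk_p\,\mu^{\nu(p)}G_p$ with $k_p\in\mathbb C((\varepsilon))[[\mu]]$.

By (17) and Lemma 7, $Y$ and the $G_p$ lie in $\mathcal O[[\zeta]]$. The $G_p$ are linearly independent modulo $(\mu,\varepsilon)$. Induction on the power of $\mu$ therefore gives $k_p\in\mathcal O$. Set $\varepsilon=0$ and use (18). This completes the proof of Proposition 6. ∎

## 7. Proof of Theorem 1

By (5), (8) and (9), it suffices to show that
$$\Xi=\Lambda\iota\big(J^{\mathcal E}(Sg_1)\cdots J^{\mathcal E}(Sg_m)\,B\big)$$
has no negative powers of $\lambda$. Here the $g_j$ are Laurent polynomials in $z$, and $B\in\mathcal K_R$ is a Taylor coefficient of $B_{\mathcal A}$.

We may drop all sufficiently negative powers of $z$ from each $Sg_j$. The corresponding operators commute with the other factors and are killed by $\Lambda\iota$. Then $\Xi$ is the expansion at $\lambda=\infty$ of $\Phi_Z(AP_B)$, where $A\in\mathcal W$ and $Z$ corresponds to the profile $Y$.

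Suppose $X=X_k$. There are only finitely many effective classes with given $h\cdot\beta$ and $c_1\cdot\beta$. So, by homogeneity, each coefficient in $\lambda$ and $a_0$ is a Laurent polynomial in $a_1,\dots,a_k$. It is therefore enough to prove the claim after the specialization of §6.

The quantity $\Phi_Z(AP_B)$ is a finite combination of Taylor coefficients of $Y$. The multipliers are rational in $\lambda$, with a common denominator $\det(\lambda-\mathcal E)^d$. By (3), their expansions at infinity have coefficients in $\mathbb C[[a_0]]$, and hence so do their numerators. By the first part of Proposition 6, up to a power of $a_0$,
$$\det(\lambda-\mathcal E)^d\,\Xi\in\mathbb C[\lambda][[a_0]] .$$

By Propositions 4 and 6, this series vanishes to order at least $d$ at every eigenvalue. Divide it with remainder by the monic polynomial $\det(\lambda-\mathcal E)^d$. The remainder has more zeros than its degree, so it is zero. Hence $\Xi\in\mathbb C[\lambda][[a_0]]$.

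For the quadric the same argument applies in $\mathbb C[\lambda]$. ∎

## 8. Proof of Theorem 2

Let $\partial_I$ run over the derivatives in the times. Put $w_v=\partial_1\partial_vF$ for $v\in H$, where $\partial_v$ is the derivative along $t_0=v$.

By [BPS], the Gromov–Witten potential satisfies equations
$$\partial_I\partial_{I'}F=\Theta_{II'}(w,\partial_1w,\partial_1^2w,\dots).\tag{19}$$
Here $\Theta_{II'}$ is a power series in $w,\hbar,Q$ whose coefficients are polynomials in the derivatives of $w$. The DZ hierarchy consists of the commuting flows $\partial_Iw_v=\partial_1\Theta_{Iv}$, and its tau-functions are the solutions of (19). One exists for any initial data $w|_{\mathbf t\in\mathbb C\cdot1}$ vanishing at $\mathbf t=\hbar=Q=0$.

### 8.1. Tau-functions satisfy the equations

For solutions of (19), each coefficient of $(\mathrm H_L)$ is a universal series of the same kind as $\Theta_{II'}$. By Theorem 1, the coefficients of negative powers of $\lambda$ vanish on $F^X$.

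For $F^X$ the string equation gives $\partial_1^mw_v=(t_m+\delta_{m,1}1,v)$, modulo $\hbar$, $Q$ and terms at least quadratic in $\mathbf t$. Taking lowest-order terms, a series that vanishes on $F^X$ is identically zero. So every tau-function satisfies $(\mathrm H_L)$.

### 8.2. The linearized equations

For the converse we use only $L=0$ and $L=-C$, where $C$ runs over
$$E_j,\quad h,\quad 2h,\quad h-E_j,\quad 2h-E_j,\quad h-E_j-E_{j'}\ (j\neq j')$$
for $X_k$, and over $f_1,f_2,f_1+f_2$ for the quadric. These classes affinely span $H^2$. They satisfy $\chi(-C)=0$ and $0<D_0\cdot C<D_0\cdot c_1$. So these equations are defined over $\mathcal N$. At $Q=0$, only the terms $n=0,-1$ survive for $L=0$, and only $n=0$ survives for $L=-C$.

**Lemma 8.** Let $\varphi$ be a symmetric bilinear form on $H[z]$. Suppose that these equations hold at $Q=0$ with $\varphi(y,y)$ in place of $B_\tau$, and that $\varphi(1,H)=0$. Then $\varphi=0$.

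*Proof.* Take the terms linear in $\sigma$. The equation for $L=0$ shows that $\varphi(U\sigma,\omega(1))$ has no negative powers of $\lambda$. The equations for $L=-C$ then give the same for $\varphi(U\sigma,\omega(v))$, for all $v\in H$. This series is $\varphi(\sigma,v)+O(\lambda^{-1})$, so
$$\varphi(U\sigma,\omega(v))=\varphi(\sigma,v).\tag{20}$$

Now $\omega(v)=(\lambda-s+z)^{-1/2}v$. Replacing $\sigma$ by $U^{-1}\sigma$ in (20) gives $\varphi(\sigma,(s-z)^mv)=\varphi(s^m\sigma,v)$. The vectors $(s-z)^mv$ span $H[z]$, so
$$\varphi(s\sigma,\sigma')=\varphi(\sigma,(s-z)\sigma')$$
for all $\sigma,\sigma'$. By symmetry, $\varphi(z\sigma,\sigma')=-\varphi(\sigma,z\sigma')$.

On elements of degree $d$ we have $s=c_1+(d+\frac12)z$. So for $\sigma,\sigma'$ of degrees $d,d'$,
$$(d+d')\,\varphi(\sigma,z\sigma')=\varphi(c_1\sigma,\sigma')-\varphi(\sigma,c_1\sigma').$$
When $d+d'=0$, the relation $\varphi(z,1)=-\varphi(1,z)$ gives $\varphi(1,z)=0$. By induction on the total power of $z$, it suffices to prove that $\varphi$ vanishes on $H\times H$.

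We have $\lambda\omega(1)=U1+\omega(c_1)$, and $\varphi(U1,\omega(v))=0$ by (20). By (1), the coefficient of $\partial_{z^\ell v}\partial_{z^{\ell'}v'}$ in $\Delta$ is a multiple of $\lambda^{1-\ell-\ell'-\deg v-\deg v'}$. It vanishes unless $\deg v+\deg v'\ge2$, because $s$ does not lower cohomological degree. On $H^2\times H^2$ it is the inverse intersection form divided by $4\lambda$.

Hence the coefficient of $\lambda^{-1}$ in $(\mathrm H_{-C})$ at $\sigma=0$ gives
$$\varphi(v,v)+\tfrac14\operatorname{tr}(\varphi|_{H^2})=0,\qquad v=\tfrac12c_1-C-\zeta\,\mathrm{pt}.\tag{21}$$
The terms in $\zeta^2$ and $\zeta$ give $\varphi(\mathrm{pt},\mathrm{pt})=0$ and $\varphi(\mathrm{pt},H^2)=0$. Now set $\zeta=0$.

For the quadric, $v$ takes the values $f_2,f_1,0$. So $\varphi(f_1,f_1)$, $\varphi(f_2,f_2)$ and the trace $2\varphi(f_1,f_2)$ all vanish.

For $X_k$, (21) shows that $\varphi(C,C-c_1)$ is independent of $C$. Second differences give $\varphi(h,E_j)=\varphi(E_j,E_{j'})=0$. Comparing $C=h$ with $C=E_j$ gives $\varphi(E_j,E_j)=-\varphi(h,h)$. So $\varphi|_{H^2}$ is $\alpha$ times the intersection form, and (21) becomes
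$$\alpha\Big(\frac{9-k}4-2+\frac{k+1}4\Big)=\frac\alpha2=0 .$$
This proves the lemma. ∎

By Lemma 8, there are constants $k_{II'}^\alpha$ such that every solution $\varphi$ of the linearized equations satisfies
$$\varphi_{II'}=\sum_\alpha k_{II'}^\alpha\,\varphi(1,\phi_\alpha).\tag{22}$$

### 8.3. Solutions are tau-functions

Let $F$ give a solution of the Hirota equations. Let $F'$ give a DZ tau-function with the same initial data $w|_{\mathbf t\in\mathbb C\cdot1}$. By §8.1 it is also a solution. We claim that $F-F'$ has zero Hessian.

Suppose not. Give the times weight $1$, give $\hbar$ weight $3$, and give $Q^\beta$ weight $D_0\cdot\beta$. Let $G$ be the lowest-weight part of $F-F'$ after discarding terms affine in $\mathbf t$. The lowest-weight part of $B_\tau-B_{\tau'}$ is then $\frac12\partial_y^2G$. So the Hessian of $G$ solves the linearized equations and satisfies (22).

Put $g_\alpha=\partial_1\partial_{\phi_\alpha}G$. Differentiating (22) gives
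$$\partial_Ig_\alpha=\sum_{\alpha'}k_{I\alpha}^{\alpha'}\,\partial_1g_{\alpha'} .$$
The initial data of this system are zero, so all $g_\alpha=0$. By (22) the Hessian of $G$ vanishes, a contradiction. Hence $F$ satisfies (19).

Finally, the string equation fixes the initial data $w_v=(t_0,v)$. It also recovers one-point invariants from two-point invariants. This gives the last assertion of Theorem 2. ∎
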